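\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbf P}
\newcommand{\En}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\St}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Transience of dynamical planar quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniform infinite planar quadrangulation (UIPQ) is recurrent. We prove that recurrence is lost once the surface is allowed to fluctuate. If the edges of a large uniform quadrangulation are flipped at any positive rate, then the total time that a random walk spends at its starting vertex is tight, and its expected range grows linearly. This happens although the dynamics is local, reversible and independent of the walk, and the map at each fixed time is a uniform quadrangulation.
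\end{abstract}
\maketitle

\section{Introduction}

A \emph{quadrangulation} is a planar map whose faces all have degree $4$. Uniform quadrangulations converge locally to the UIPQ \cite{Kr}, the counterpart of Angel and Schramm's uniform infinite planar triangulation \cite{AS}. Extending a theorem of Benjamini and Schramm \cite{BS}, Gurel-Gurevich and Nachmias \cite{GN} proved that both limits are recurrent. Their theorem concerns a frozen surface. Random maps also carry a standard dynamics, the \emph{edge flip}, which has been used to simulate two-dimensional quantum gravity since the 1980s \cite{KKM}. In this paper we show that the moving surface is transient.

We use the flips of Caraceni and Stauffer \cite{CaS}. Erasing an edge between two distinct faces leaves a hexagon, and a flip redraws the edge rotated by one corner, clockwise or counterclockwise. An edge with the same face on both sides has an endpoint of degree $1$, enclosed by two parallel edges. Either flip reattaches this vertex to the other common endpoint of those edges. Vertices keep their identities.

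Fix $\eps>0$. Let $q_0$ be a uniform rooted quadrangulation with $n$ faces, and obtain $(q_t)_{t\ge0}$ by flipping each edge in each direction at rate $\eps/2$. Let $(X_t)_{t\geq 0}$ start at a uniform vertex and cross each currently incident edge at rate $1$. Write $\prob_n$ for the law of this process and put
$$L_T=\int_0^T\mathbf 1_{\{X_t=X_0\}}\,dt .$$
We always let $n\to\infty$ first, so that the geometry seen at a fixed time is that of the UIPQ.

\begin{theorem}\label{main}
For every $\eps>0$ the walk is transient, in the sense that
$$\lim_{M\to\infty}\ \sup_{T>0}\ \limsup_{n\to\infty}\ \prob_n(L_T>M)=0 .$$
\end{theorem}

\begin{corollary}\label{range}
For every $\eps>0$ there is $c>0$ such that for all $T>0$
$$\liminf_{n\to\infty}\E_n\big|\{X_t:t\le T\}\big|\ge cT .$$
\end{corollary}

For $\eps=0$ the limit in Theorem \ref{main} equals $1$, by \cite{GN}. Thus arbitrarily slow flips change the type of the walk. Compare this with dynamical percolation on $\mathbb Z^d$, where the walk has the same type as on the static lattice \cite{PSS}. Transient walks on changing weights in $\mathbb Z^2$ were constructed in \cite{ABGK}, but there the changes respond to the position of the walk.

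\subsection{Random walks and flips on planar maps}
Much is now known about walks on frozen maps. For several models the spectral dimension is $2$ \cite{GM} and the displacement exponent is known \cite{GH}. For tree-weighted maps, recent work obtains convergence to Liouville quantum gravity and Liouville Brownian motion \cite{HY,OA}.

Less is known about flips. Measure time so that each edge flips at rate $1$. Budzinski \cite{Bu} showed that triangulations need time at least of order $n^{1/4}$ to mix. Caraceni and Stauffer \cite{CaS} showed that the relaxation time for quadrangulations is between $cn^{1/4}$ and $Cn^{9/2}$. Such an upper bound cannot give transience: we need flips to separate two vertices to volume scale $s$ in time much smaller than $s$.

\subsection{The method}
Encode the map by Schaeffer's labeled tree, with labels measuring distance from the starting vertex $x$, and root the tree at the walker. The walker is close to $x$ when the label of the root is close to the minimum. At volume scale $s$ we randomize the signs of the label increments on a path of about $s^{1/2}$ edges, and the position of the root among about $s^{3/5}$ corners. After this the root has minimal label with probability at most about $s^{-4/5}$. We show that flips perform the randomization at a cost of about $s^{3/4}$ in the Dirichlet form. Transience follows because $3/4<4/5$.

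The main difficulty is that changing one sign is not a local change of the map. It shears the map along geodesics, and the intermediate maps do not determine where the shear began. We therefore begin and end every shear at the walker, whose position is part of the state.

Comparing flips with moves on labeled trees, and in particular moving a leaf by flips, is the strategy of \cite{CaS}, which follows \cite{DS}. Shearing along a geodesic is close in spirit to Bettinelli's slit-slide-sew bijections \cite{Be}.

\subsection{Scope}
We treat only quadrangulations, and we do not construct the dynamics in infinite volume. We do not expect the exponents above to be optimal, and the decay rate of $\prob_n(X_t=X_0)$ remains open.

\section{Preliminaries on Dirichlet forms and labeled trees}

\subsection{The Dirichlet form}
A \emph{state} is an isomorphism class of triples $a=(q,x,y)$, where $q$ is an unrooted quadrangulation with $n$ faces and $x,y$ are vertices. Put $m(a)=1/|\mathrm{Aut}(a)|$. The process $(q_t,X_0,X_t)$ is a Markov chain on states. It is reversible with respect to $m$, since every flip or step is undone by another of the same rate. Its initial law is $m$ conditioned on $\Delta=\{x=y\}$.

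Let $N$ be the number of rooted quadrangulations with $n-1$ faces. By Tutte's formula the number with $n$ faces is between $N$ and $12N$. Multiplying by $(n+2)/4n$ gives
\begin{equation}\label{mass}
N/4\le m(\Delta)\le 12N .
\end{equation}

A \emph{move} is an isomorphism class of a state together with an edge and an instruction: flip it clockwise, flip it counterclockwise, or (if it is incident to $y$) send $y$ across it. For a function $F$ on states, let $\D(F)$ be the sum over all moves of the squared change of $F$, and let $\|F\|^2=\sum_am(a)F(a)^2$. Quadrangulations are bipartite, so an automorphism fixing $x$ and an edge is trivial. Hence the Dirichlet form $\En$ of the chain with respect to $m$ satisfies
\begin{equation}\label{DE}
\D(F)\le\max(2,4/\eps)\,\En(F).
\end{equation}

\subsection{Diagrams and labeled trees}
We need Schaeffer's construction \cite{ChS} in a form that allows the corners of one vertex to have different labels; compare \cite{BDG}. List the corners of a plane tree cyclically in contour order. A \emph{diagram} is a plane tree with integer labels $\ell(i)$ on its corners, defined up to a common constant, such that $\ell(i+1)\ge\ell(i)-1$. \emph{Side} $i$ is the edge side running from corner $i$ to corner $i+1$, and its \emph{increment} is $\ell(i+1)-\ell(i)$.

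Add a vertex $x$ in the face of the tree. The \emph{successor} of corner $i$ is the first corner after $i$ with label $\ell(i)-1$, or $x$ if $\ell(i)$ is minimal. Draw an arc from every corner to its successor, running forward along the contour. The arcs do not cross, and they cut the face of the tree into one \emph{region} for each side. If side $i$ has increment $k$, its region is bounded by the side itself, by the $k+1$ arcs of the successor path from $i+1$ to the successor of $i$, and by the arc from $i$.

Erasing the tree edges leaves the \emph{map of the diagram}. It has one face for each tree edge, whose degree is $4$ plus the sum of the increments of the two sides of that edge. The proof of the next lemma is a standard argument on orientations with prescribed circulations, see \cite{Pr}.

\begin{lemma}\label{decode}
A diagram is determined by its map and the vertex $x$.
\end{lemma}
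\begin{proof}
Orient each arc towards the successor. Every vertex has a directed path to $x$. On going around a face in the direction of its two successor paths, exactly two edge sides are traversed backwards. The tree edge joins the corners reached at the ends of these two, and the increments are read from the lengths of the successor paths. So it suffices to recover the orientation.

View two orientations with these properties as $\pm1$-valued $1$-forms. Their difference has zero circulation around every face, so it is the gradient of a function $g$. This function is nondecreasing along directed paths of the first orientation and nonincreasing along those of the second. Thus $g(v)\le g(x)\le g(v)$ for all $v$, and the orientations agree.
\end{proof}

The \emph{predecessor} of corner $i$ is the last corner before $i$, other than $i$, whose label is at most $\ell(i)$. It exists unless $i$ is the unique minimum. Two facts follow from the definitions.
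\begin{enumerate}
\item[(P1)] If $j$ is the predecessor of $i$, then the arc from $i$ lies on the successor path bounding the region of side $j$.
\item[(P2)] Among the iterated predecessors of a corner, those with equal labels have the same successor.
\end{enumerate}

A \emph{labeled tree} is a diagram in which all corners of each vertex have the same label. We normalize its minimal label to $1$. Its map is then a quadrangulation, and labels are distances from $x$. Let $\Theta$ be the set of labeled trees with $n-1$ edges and a root corner, and write $q(\theta)$ for the map of $\theta\in\Theta$. Marking the arc from the root gives a bijection between $\Theta$ and quadrangulations with $n-1$ faces, a marked vertex and a marked edge. The set $A\subset\Theta$ of \emph{well-labeled} trees, those whose root has label $1$, corresponds to rooted quadrangulations \cite{ChS}. So $|A|=N$.

\subsection{The infinite well-labeled tree}\label{CDsec}
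We use the following results of Chassaing and Durhuus \cite{CD}; see also \cite[Section 2]{LM}. Let $\rho_u$ be the law of a critical geometric Galton--Watson tree with root label $u$ and independent uniform increments in $\{-1,0,1\}$. The probability that it has at least $s$ edges is of order $s^{-1/2}$. For $u\ge1$ all its labels are positive with probability
$$w(u)=\frac{u(u+3)}{(u+1)(u+2)} .$$

A uniform element of $A$ converges in law, generation by generation, to an infinite tree with a single spine $v_0,v_1,\ldots$. The spine labels form a Markov chain on the positive integers, started at $1$, with transition probabilities
\begin{equation}\label{spine}
p(u,u')=\frac{w(u)^2}{3}\,\frac{d(u')}{d(u)},\qquad |u-u'|\le1,
\end{equation}
where $cu^4\le d(u)\le Cu^4$. Given these labels, a spine vertex with label $u$ carries a left and a right side tree, each with law $\rho_u$ conditioned to be positive. All side trees are conditionally independent. We set $w=d=0$ on nonpositive integers.

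This tree encodes the UIPQ \cite{Me}, whose ball of radius $R$ has at most $CR^4$ vertices in expectation \cite{CD}. The root degree of the UIPQ has an exponential tail \cite[Proposition 9]{BC}.

\section{Performing tree operations by flips}

For $\theta\in\Theta$ define a state $S(\theta)$ as follows. Double the marked edge of $q(\theta)$, place a new vertex $y$ between the two copies, and join $y$ to the vertex of the root corner. The map $S$ is injective and $m(S(\theta))=1$. We write $F(\theta)$ for $F(S(\theta))$. In this section we bound the change of $F$ under two operations on $\theta$.

\subsection{Moving the root}
Let $\theta^-$ be $\theta$ rerooted at the predecessor of its root. If there is none, let $\theta^-=\theta$.

\begin{lemma}\label{root}
For every $F$ we have $\sum_{\theta\in\Theta}(F(\theta)-F(\theta^-))^2\le C\D(F)$.
\end{lemma}
\begin{proof}
Suppose $y$ lies inside a doubled edge $e$ of $q(\theta)$ and is attached to its endpoint $v$. Flipping the edge at $y$ attaches it to the other endpoint. If $e'$ is next to $e$ at $v$ along a face $f$, then a flip of the copy of $e$ separating $y$ from $f$ puts $y$ inside a doubled $e'$.

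By (P1) the marked edges of $\theta$ and $\theta^-$ lie on a common face. So at most eight flips lead from $S(\theta)$ to $S(\theta^-)$. Each state on the way determines $q(\theta)$, $x$ and an edge of that face, and hence determines $\theta$ up to eight choices. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Changing a sign}
Fix $\theta\in\Theta$ and attach a new leaf $y$ in its root corner. Number the corners of the enlarged tree modulo $2n$, so that $0$ and $2n-2$ are the two halves of the root corner and $2n-1$ is the corner of $y$. Let $\beta_i$ be the increment of side $i$ in $\theta$, and let $\beta_i=-1$ on \emph{both} new sides. Then $\sum_i\beta_i=-2$, so adding $2$ to any one $\beta_i$ gives the increments of a diagram. Call this diagram $\theta_i$ and its map $M_i$.

If $i$ is a new side, then $M_i$ is a quadrangulation, and we let $\St_i$ consist of the single state $(M_i,x,y)$. In particular $\St_{2n-2}=\{S(\theta)\}$. Otherwise $M_i$ has one hexagon and one face of degree $2$ at $y$, and all its other faces have degree $4$. In this case let $\St_i$ consist of the states obtained by collapsing the face of degree $2$ to an edge and drawing one of the three long diagonals of the hexagon. Any two of these differ by a flip.

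\begin{lemma}\label{slide}
\begin{enumerate}
\item If corner $i$ has predecessor $j$ in $\theta_i$, then $\St_i\cap\St_j\ne\emptyset$.
\item For exactly two values of $i$, corner $i$ has no predecessor in $\theta_i$. The two corresponding sets $\St_i$ contain states that differ by a flip of the only edge at $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Side $i$ has increment at least $1$ in $\theta_i$, so the successor path bounding its region has at least two arcs. Let $u_2,u_1,u_0$ be the last three points of this path. Draw an extra arc from $i$ to $u_2$, cutting off the quadrilateral $i,u_2,u_1,u_0$, and call the resulting map $U_i$. Now the region of every side $k$ has $\beta_k+2$ arcs. Hence $U_i$ has one face of degree $2$, at $y$, and all other faces have degree $4$. Collapsing that face gives a state $Q_i\in\St_i$.

(1) The diagram $\theta_j$ is obtained from $\theta_i$ by raising the labels on the interval $J=(j,i]$ by $2$. We claim that only the arc from $i$ changes. Every other corner of $J$ has label greater than $\ell(i)$, so its successor lies in $J$. If the search for the successor of a corner outside $J$ gets past $j$, then it seeks a label below $\ell(j)$, which does not occur in $J$ in either diagram. Finally, the new successor of $i$ is the first later corner with label $\ell(i)+1$, which is $u_2$.

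Thus $U_i$ is $M_j$ together with the old arc from $i$. By (P1), this arc separates the extra quadrilateral from the region of side $j$. Therefore $Q_i\in\St_j$.

(2) Define $b:\mathbb Z\to\mathbb Z$ by $b(k+1)-b(k)=\beta_k$, with $b$ equal to the labels of $\theta$ on $[0,2n-2]$. Then $b(k+2n)=b(k)-2$, and $b$ gives the labels of $\theta_i$ on $(i-2n,i]$. So $i$ has no predecessor exactly when $b(k)>b(i)$ for all $k<i$. As $b$ decreases by at most $1$ in a step, there is one such $i$ for each value of $b$. This gives two residues, represented by $i<j<i+2n$ with $b(j)=b(i)-1$.

In both $\theta_i$ and $\theta_j$, each of the intervals $(i,j]$ and $(j,i+2n]$ has its unique minimum at its last corner. So corners other than $i$ and $j$ have the same successors in the two diagrams. Both $U_i$ and $U_j$ contain an arc from $i$ to $j$ and an arc from $j$ to $i$, with $x$ between them. The vertex $x$ is joined to $i$ in $U_i$ and to $j$ in $U_j$, as required.
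\end{proof}

Call $\theta$ \emph{$(h,D)$-tame} if its root has label less than $h$ and every vertex of $q(\theta)$ within distance $h$ of $x$ has degree at most $D$. If the edge $e$ has nonzero increments, let $\theta^e$ be the tree obtained by reversing their signs.

\begin{lemma}\label{sign}
Let $\mathcal C$ be a set of pairs $(\theta,e)$ such that $\theta$ and $\theta^e$ are $(h,D)$-tame and the endpoints of $e$ have labels less than $h$ in both. Suppose each tree occurs as $\theta$ or $\theta^e$ for at most $k$ pairs. Then for every $F$
$$\sum_{(\theta,e)\in\mathcal C}\big(F(\theta)-F(\theta^e)\big)^2\le CkhD^2\,\D(F).$$
\end{lemma}
\begin{proof}
Start at $i\in[0,2n-2]$ with $b(i)<h$ and apply Lemma \ref{slide}(1) as long as possible. At each step we pass to the last earlier integer at which $b$ is no larger. We never go below $-2n$, since $b$ takes the value $3$ on $[-2n,-2]$ and is at least $4$ below $-2n$. On each of $[0,2n-2]$ and $[-2n,-2]$ we follow predecessors in $\theta$. By (P2) and tameness there are at most $ChD$ steps.

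Using Lemma \ref{slide}(2) if necessary, we obtain a path of at most $ChD$ flips from $S(\theta)$ to any state of $\St_i$. Each flip is \emph{attached} to a pair $(\theta,i')$: it flips either the diagonal in a state of $\St_{i'}$, or the edge at $x$ in $Q_{i'}$ for one of the two exceptional $i'$. Each $i'$ is used a bounded number of times.

Now let $i,j$ be the sides of $e$, with $(\beta_i,\beta_j)=(-1,1)$. The diagrams $\theta_i$ and $(\theta^e)_j$ coincide, because both have increment $1$ on both sides of $e$. Joining two paths as above, we connect $S(\theta)$ to $S(\theta^e)$ by at most $ChD$ flips.

It remains to count the pairs $(\theta,i')$, with $\theta$ tame, to which a given move is attached. When $i'$ is not a new side, the corners with successor $y$ in $\theta_{i'}$ form two groups, one in $[0,i']$ and one in $(i',2n-2]$. The corners in each group have a common successor in $\theta$, at distance at most $h$ from $x$. Thus $y$ has degree at most $2D+2$ in $M_{i'}$. We recover $M_{i'}$ from the move by deleting one edge and doubling an edge at $y$. The deleted edge is either the flipped edge or one of the two edges enclosing $x$. When $i'$ is a new side, $M_{i'}$ is the state itself. So there are at most $CD$ possibilities for $M_{i'}$.

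By Lemma \ref{decode}, $M_{i'}$ determines the diagram. Since $i'$ is a side of the tree edge of the hexagon, or of the edge at $y$ if there is no hexagon, the diagram determines $(\theta,i')$ up to two choices. Each move is therefore used at most $CkD$ times, and Cauchy--Schwarz finishes the proof.
\end{proof}

\section{Averaging over scales}

This section proves the following inequality, which contains the transience.

\begin{theorem}\label{hardy}
For every $\delta>0$ there is $K<\infty$ such that for every $\lambda>0$, all $n\ge n_0(\delta,\lambda)$ and every $F$ with values in $[0,1]$,
$$\sum_{\theta\in A}F(\theta)\le\delta N+K\sqrt{N\big(\D(F)+\lambda\|F\|^2\big)} .$$
\end{theorem}

The two sides of a tree edge cut the contour into two intervals of corners. The \emph{weight} of the edge is the size of the interval containing the root. If $n$ is large in terms of $s$, the edges of weight at most $s$ form a path from the root vertex, and their root intervals are nested. Let $B(s)$ be the largest of these intervals, or just the root corner if there is none. The sets $B(s)$ obtained from the different roots of one tree partition its corners into \emph{blocks}.

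For $\sigma\le\sigma'\le s$, the \emph{$(\sigma,\sigma',s)$-class} of $\theta$ consists of the trees obtained by moving the root within $B(\sigma)$ and choosing arbitrary signs for the nonzero increments on edges with weight in $(\sigma',s]$. These operations change neither the block nor this set of edges. So the classes partition $\Theta$, and each is a product $B(\sigma)\times\{\pm1\}^k$.

From now on $r$ is a large power of $2$ and $\eta=1/20$. Let $\Pi_r$ be the averaging operator over $(r^{12},r^{12},r^{20})$-classes, and let $\Pi'_r$ be the one over $(r^{12},(2r)^{12},r^{20})$-classes. Both are orthogonal projections on $\ell^2(\Theta)$. Every $\Pi'_r$-class is contained in a $\Pi_r$-class and in a $\Pi_{2r}$-class.

\subsection{Typical well-labeled trees}
Call $\theta\in A$ \emph{$r$-good} if the following hold.
\begin{enumerate}
\item[(a)] $|B(r^{12})|\ge r^{12-\eta}$, and the labels in $B(r^{12})$ are at most $r^{3+\eta}$.
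\item[(b)] At most $r^{10+\eta}$ edges have weight at most $r^{20}$, and the labels in $B(r^{20})$ are at most $r^{5+\eta}$.
\item[(c)] At most $r^\eta$ corners have label $1$, and at most $r^{50}$ have label at most $2r^{12}$.
\item[(d)] If the signs on the edges with weight in $((2r)^{12},r^{20}]$ are resampled uniformly, the tree remains in $A$ with probability at most $r^{-4+\eta}$.
\end{enumerate}

\begin{lemma}\label{good}
For every $\delta>0$ there is $r_0$ such that for every $r_1$ and all large $n$, all but $\delta N$ trees in $A$ are $r$-good for every $r\in[r_0,r_1]$.
\end{lemma}
\begin{proof}
The number of corners with label at most $R$ is at most twice the number of vertices with label at most $R+1$. So (c) follows from the degree and volume bounds in Section \ref{CDsec}, Markov's inequality and local convergence. For the other conditions it suffices to show that the infinite tree almost surely satisfies them for all large $r$. Indeed, our bounds at scale $r$ will depend only on a finite part of that tree.

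Fix a small $\gamma>0$. Consider the first $k$ spine steps together with the side trees at $v_0,\ldots,v_{k-1}$. By \eqref{spine}, their law has density at most $Ck^4$ with respect to the \emph{free} law, under which the spine increments are uniform and the side trees are unconditioned. Under the free law each of the following events has superpolynomially small probability:
\begin{itemize}
\item fewer than $k/2$ spine steps are nonzero;
\item every side tree has fewer than $k^{2-\gamma}$ edges;
\item the side trees have at most $k^{2+\gamma}$ edges in total, and some label exceeds $k^{1/2+\gamma}$.
\end{itemize}
For the last event, note that contours are simple random walks, so heights above $k^{1+\gamma}$ are negligible, and then apply Hoeffding's inequality to the labels.

Conditioning a side tree to be positive multiplies probabilities by at most $3/2$. Hence the total size exceeds $k^{2+\gamma}$ with probability at most $Ck^{-\gamma/2}$. We use Borel--Cantelli, along powers of $2$ for this last bound. Almost surely the $k$-th spine edge has weight $k^{2+o(1)}$, the labels on its root side are at most $k^{1/2+o(1)}$, and eventually at least half of the first $k$ steps are nonzero. This gives (a) and (b).

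For (d) we need an estimate on simple random walk $(Y_j)$. Put $\psi=(2w^2/(3-w^2))^{1/2}\le1$ and $\varphi(u)=(u+3)^3$. For $u\ge1$ we have
$$\psi(u)^{-2}\ge1+\frac{6}{u(u+3)}\ge\Big(1+\frac3{(u+3)^2}\Big)^2=\Big(\frac{\varphi(u-1)+\varphi(u+1)}{2\varphi(u)}\Big)^2 .$$
So $\varphi(Y_k)\prod_{j<k}\psi(Y_j)$ is a nonnegative supermartingale. Since the probabilities \eqref{spine} sum to $1$, the process $d(Y_k)\prod_{j<k}\psi(Y_j)^2$ is a martingale. Stop them on leaving $(0,k^{1/2-\gamma})$, which happens before time $k$ except with superpolynomially small probability. This gives, for $u\geq 1$,
\begin{equation}\label{killed}
\E_u\prod_{j<k}\psi(Y_j)\le C_\gamma u^3k^{-3/2+3\gamma},\qquad
\E_1\prod_{j<k}\psi(Y_j)^2\le C_\gamma k^{-2+4\gamma}.
\end{equation}

Let $T_j$ be the time of the $j$-th nonzero spine step and let $Z_j$ be the label of $v_{T_j}$. Put $k_1=\lceil r^{6+\gamma}\rceil$, $k_2=\lfloor r^{10-\gamma}\rfloor$, $z=\lceil2k_1^{1/2+\gamma}\rceil$ and $H=k_2^{1/2+\gamma}$. Almost surely, for large $r$, the nonzero steps numbered $k_1+1,\ldots,k_1+k_2$ are among those resampled in (d), and $Z_{k_1+k_2}\le H$. Moreover, if we keep the root label equal to $1$, the new label of $v_{T_{k_1}}$ is at most $z$ except with superpolynomially small probability over the signs.

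Now give $v_{T_{k_1}}$ the label $z$ and resample the next $k_2$ signs. Let $P_r$ be the probability, given the tree, that the side trees at $v_i$ for $T_{k_1}\le i<T_{k_1+k_2}$ all have positive labels. By monotonicity in the starting label, it suffices to prove that $P_r\le r^{-4+\eta}/2$ eventually.

If a spine label changes from $u$ to $u'$, its two side trees stay positive with probability $\min(1,w(u')/w(u))^2\le w(u')/w(u)$. Multiply by the weights in \eqref{spine} and sum over the time spent at a label before the next nonzero step. By Cauchy--Schwarz,
$$\sum_{g\ge1}\Big(\frac{w(u)w(u')}3\Big)^g\le\frac{\psi(u)\psi(u')}2 .$$
Consequently
\begin{align*}
\E\big[P_r;\,Z_{k_1+k_2}\le H\,\big|\,Z_{k_1}=u\big]
&\le\E_u\Big[\frac{d(Y_{k_2})}{d(u)}\prod_{j<k_2}\psi(Y_j);\,Y_{k_2}\le H\Big]\ \E_z\prod_{j<k_2}\psi(Y_j)\\
&\le C_\gamma\,\frac Hu\,z^3k_2^{-3/2+3\gamma}.
\end{align*}
Here we used $d\le CH\varphi$ on $[0,H]$, the supermartingale, and \eqref{killed}. The second bound in \eqref{killed} gives $\E[1/d(Z_{k_1})]\le C_\gamma k_1^{-2+4\gamma}$. So $\E[1/Z_{k_1}]\le C_\gamma k_1^{-1/2+\gamma}$ by Jensen's inequality. Altogether
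$$\E\big[P_r;\,Z_{k_1+k_2}\le H\big]\le (k_1/k_2)\,r^{O(\gamma)}=r^{-4+O(\gamma)} .$$
For $\gamma$ small enough, Markov's inequality and Borel--Cantelli give (d).
\end{proof}

\subsection{A Poincar\'e inequality at one scale}
Let $W_r$ be the union of the $\Pi_r$-classes that contain an $r$-good tree.

\begin{lemma}\label{poincare}
For $r$ large, $n\ge n_0(r)$ and every $F$ with values in $[0,1]$,
$$\sum_{\theta\in W_r}(F-\Pi_rF)^2(\theta)\le Cr^{15+5\eta}\,\D(F)+r^{-20}N .$$
\end{lemma}
\begin{proof}
Put $h=r^{5+2\eta}$, $D=r^\eta$ and $V=r^{50}$. Call a tree \emph{regular} if it is $(h,D)$-tame and the labels in $B(r^{20})$ are less than $h-1$. This property does not depend on the position of the root in $B(r^{12})$. We first show that at most $r^{-40}N$ trees in $W_r$ are not regular.

Start from an $r$-good tree and resample its signs. Each label is shifted by the difference between a new and an old partial sum of increments along the path. By (b), the largest absolute shift $\Xi$ is always at most $2r^{10+\eta}$. It is at most $2r^{5+\eta}$ for all but a fraction $2e^{-r^\eta/2}$ of the class. After normalization each label changes by at most $2\Xi$. Hence every tree in $W_r$ has root label at most $r^{11}$ and, by (c), at most $V$ corners with label at most $r^{12}$. Rerooting at a minimal corner shows that $|W_r|\le VN$. So the condition on labels fails for at most $2e^{-r^\eta/2}VN$ trees.

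Suppose next that $\theta\in W_r$ and that $q(\theta)$ has a vertex $v$ of degree greater than $D$ within distance $h$ of $x$. Root $q(\theta)$ at an edge leaving $v$. For large $n$ there are at most $Ce^{-cD}N$ such rooted quadrangulations. The ball of radius $2r^{11}$ around $v$ contains $x$ and the marked edge, and it has at most $V$ edges. So each rooted quadrangulation arises from at most $2V^2$ trees. This proves the claim.

The Efron--Stein inequality on each class bounds the sum in the lemma by
$$\sum_{\theta\in W_r}(F-\bar F)^2(\theta)+\sum_{\theta\in W_r}\sum_e\big(F(\theta)-F(\theta^e)\big)^2 .$$
Here $\bar F$ averages the root over $B(r^{12})$, and $e$ runs over the at most $r^{10+\eta}$ resampled edges. Terms involving a tree that is not regular contribute at most $r^{-20}N$. By Lemma \ref{sign}, the rest of the second sum is at most $Cr^{10+\eta}hD^2\D(F)=Cr^{15+5\eta}\D(F)$.

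For the first sum, fix a regular tree and its block $B=B(r^{12})$. Let $i_0$ be the first corner of $B$ at which the minimal label of $B$ occurs. Let $i_*$ be its predecessor, or $i_0$ itself if there is none. From any $i\in B$, iterating the predecessor leads to $i_*$. If $i$ is at or after $i_0$, the corners visited before $i_*$ lie in $B$. If $i$ is before $i_0$, their successors lie in $B$. In both cases their labels lie between the extreme labels of $B$, and label differences in $B$ are constant on the class. By (a) and (P2) there are at most $Dr^{3+\eta}$ steps.

The contribution of $B$ is at most the sum over $i\in B$ of the squared difference of $F$ between the roots $i$ and $i_*$. Apply Cauchy--Schwarz along the paths above. A given corner is used by at most two blocks, its own and that of its successor, and so by at most $2r^{12}$ paths. Lemma \ref{root} now bounds the regular part of the first sum by $CDr^{15+\eta}\D(F)$.
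\end{proof}

\noindent\textbf{Proof of Theorem \ref{hardy}.}
Take $r_0$ from Lemma \ref{good} with $\delta/2$, increased if necessary, and let $r_1>r_0$. Let $G$ be the set of trees that are $r$-good for all $r\in[r_0,r_1]$, and put $g_r=\Pi'_r\mathbf 1_G$.

A member of the $\Pi'_r$-class of $\theta\in G$ lies in $A$ only if its root has label $1$ in $\theta$ and the old root remains minimal. By (a), (c) and (d) this gives $\Pi'_r\mathbf 1_A\le r^{-16+3\eta}$ on $G$. Therefore
\begin{equation}\label{norm}
\langle g_r,g_r\rangle=\langle\mathbf 1_G,\Pi'_r\mathbf 1_G\rangle\le r^{-16+3\eta}N .
\end{equation}
Since $\Pi'_r\Pi_r=\Pi_r$ and $\Pi'_r\Pi_{2r}=\Pi_{2r}$, we have
$$\langle\mathbf 1_G,F\rangle=\langle\mathbf 1_G,F-\Pi_{r_0}F\rangle+\sum_{r_0\le r<r_1}\big\langle g_r,(F-\Pi_{2r}F)-(F-\Pi_rF)\big\rangle+\langle g_{r_1},\Pi_{r_1}F\rangle .$$
In the sum, $g_r$ is supported on $W_r\cap W_{2r}$. By Lemma \ref{poincare} and \eqref{norm},
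$$\langle\mathbf 1_G,F\rangle\le C\Big(r_0^8+\sum_{r\ge r_0}r^{-1/2+4\eta}\Big)\sqrt{N\D(F)}+Cr_0^{-10}N+r_1^{-7}\sqrt N\,\|F\| .$$
The series converges because $r$ runs over powers of $2$ and $4\eta<1/2$. Choose $r_0$ so that $Cr_0^{-10}\le\delta/2$, and then $r_1$ so that $r_1^{-14}\le\lambda$. Since $|A\setminus G|\le\delta N/2$, the theorem follows. \qed

\section{Proof of main results}

We first transfer Theorem \ref{hardy} from well-labeled trees to $\Delta$.

\begin{lemma}\label{diagonal}
For every $\delta,\eps>0$ there is $K<\infty$ such that for every $\lambda>0$, all large $n$ and every $F$ with values in $[0,1]$,
$$\sum_{a\in\Delta}m(a)F(a)\le\delta N+K\sqrt{N\big(\En(F)+\lambda\|F\|^2\big)} .$$
\end{lemma}
\begin{proof}
The infinite well-labeled tree almost surely has a leaf whose label exceeds that of its parent. So the UIPQ has a vertex of degree $1$ other than its root. The law of a uniform vertex has density at most $4$ with respect to that of the root vertex. Hence there are $R$ and $V$, depending on $\delta$, such that for large $n$ all $(q,x,x)\in\Delta$ outside a set of mass $\delta N/2$ have two properties. Some $y\ne x$ within distance $R$ of $x$ has degree $1$, and at most $V$ edges meet the ball of radius $R+2$ around $x$.

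From such a state, send the walker to $y$ along a geodesic. After at most one flip of the edge at $y$, the state has the form $S(\theta)$. Then move the root through predecessors, as in Lemma \ref{root}, until it has label $1$. This takes at most $V$ rerootings.

A state on the geodesic determines the initial state. Any later state determines the pointed quadrangulation $q(\theta)$, from which the initial state is recovered by inserting $y$ in one of at most $2V$ ways. So there is $K_1=K_1(\delta)$ bounding the length of these paths, the number of times a move is used, and the number of paths ending at a given element of $A$. By Cauchy--Schwarz and $m\le1$,
$$\sum_{a\in\Delta}m(a)F(a)\le\delta N/2+K_1\sum_{\theta\in A}F(\theta)+\sqrt{K_1^3N\D(F)} .$$
Apply Theorem \ref{hardy} with $\delta/(2K_1)$, and then \eqref{DE}.
\end{proof}

Let $\mathcal L$ be the generator of the chain. For $\Delta'\subset\Delta$ let $\tau$ be the hitting time of $\Delta'$, and put $F(a)=\E_ae^{-\lambda\tau}$. The function $\mu=(\lambda-\mathcal L)F$ is nonnegative and vanishes off $\Delta'$, while $F=1$ on $\Delta'$. Hence
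$$\mathrm{Cap}_\lambda(\Delta'):=\sum_am(a)\mu(a)=\En(F)+\lambda\|F\|^2 .$$
Lemma \ref{diagonal} shows that for large $n$, and every $\Delta'\subset\Delta$,
\begin{equation}\label{cap}
m(\Delta')\le\delta N+K\sqrt{N\,\mathrm{Cap}_\lambda(\Delta')},
\end{equation}
where $K$ does not depend on $\lambda$.

\medskip
\noindent\textbf{Proof of Theorem \ref{main}.}
Take $\lambda=1/T$ and $U=(\lambda-\mathcal L)^{-1}\mathbf 1_\Delta$, so that $\E_aL_T\le eU(a)$ for $a\in\Delta$. For $u>0$ let $\Delta'=\{a\in\Delta:U(a)>u\}$. By reversibility,
$$u\,\mathrm{Cap}_\lambda(\Delta')\le\sum_am(a)\mu(a)U(a)=\sum_{a\in\Delta}m(a)F(a)\le12N .$$
Using \eqref{cap}, \eqref{mass} and Markov's inequality, we obtain
$$\limsup_{n\to\infty}\prob_n(L_T>M)\le4\delta+4K\sqrt{12/u}+eu/M .$$
The right side does not depend on $T$. Let $M\to\infty$, then $u\to\infty$, and then $\delta\to0$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{range}.}
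Choose a uniform oriented edge of $q_0$ and start the walk at its head. Let $\phi_n(T)$ be the probability that it avoids the tail until time $T$. The mean degree is $\bar d=4n/(n+2)$.

Take $\Delta'=\Delta$ and $\delta=1/8$ in \eqref{cap}. Together with \eqref{mass}, this gives $\mathrm{Cap}_\lambda(\Delta)\ge c_1m(\Delta)$ for every $\lambda$ and all large $n$, with $c_1=c_1(\eps)>0$. The chain leaves $\Delta$ only by a step of the walk, and $1-e^{-\lambda\tau}\le\mathbf 1_{\{\tau>T\}}+\lambda T$. So the definition of $\mu$ gives
$$c_1\le\lambda+\bar d\,\big(\phi_n(T)+\lambda T\big).$$
Letting $n\to\infty$ and then $\lambda\to0$, we get $\liminf_n\phi_n(T)\ge c_1/4$ for every $T$. By time reversal, the expected rate at which the walk enters a new vertex at time $t$ is $\bar d\,\phi_n(t)$. Since $\phi_n$ is nonincreasing, the expected range is at least $\bar d\,T\phi_n(T)$, and the corollary holds with $c=c_1$. \qed

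\end{document}
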